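# Small chambers of real plane curves: equivariant versus rigid isotopy, and ovals that cannot be contracted

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large degree there are two nonsingular real plane curves that are equivariantly isotopic in $\mathbb{CP}^2$ but not rigidly isotopic. There is also a curve with an empty oval that cannot be contracted to a solitary node, contrary to a conjecture of Itenberg and Viro. Both results come from a rigid isotopy class that, up to projective transformations, is confined to a tiny neighbourhood of one line arrangement.

## 1. Introduction

A real plane curve is *nonsingular* if its complex point set is nonsingular. Two nonsingular curves of degree $d$ are *rigidly isotopic* if a path of nonsingular real curves of degree $d$ joins them (Rokhlin [R]). They are *equivariantly isotopic* if an isotopy of $\mathbb{CP}^2$ commuting with complex conjugation takes one complex point set to the other. We settle two problems about rigid isotopy.

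**Does equivariant isotopy imply rigid isotopy?** This is stated as open by Degtyarev and Kharlamov [DK, §4.7]. The answer is yes for $d\le6$, by the classifications of Klein, Kharlamov and Nikulin. Marin and Fiedler found curves of degree 7 with the same complex scheme that are not rigidly isotopic, but equality of complex schemes is a weaker condition than equivariant isotopy. See [DK] for these results. The analogous question for real surfaces has a negative answer (Kharlamov and Kulikov [KK]). Orevkov [O] found complex schemes that are realizable pseudoholomorphically but not algebraically.

**Can every empty oval be contracted?** The Itenberg–Viro conjecture says that any empty oval can be shrunk to a solitary node along a path of curves that are nonsingular until the last moment. Itenberg proved this for sextics [I]. See [G] for the conjecture and its origin in Klein's work. To my knowledge both problems have remained open.

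**Theorem 1.** *For every sufficiently large $d$ there are two nonsingular real plane curves of degree $d$ that are equivariantly isotopic but not rigidly isotopic. The equivariant isotopy can be chosen to pass through symplectic surfaces.*

**Theorem 2.** *For every sufficiently large $d$ there is a nonsingular real plane curve $F_0$ of degree $d$ with an empty oval $O$ that has the following property. Let $F_t$, $0\le t\le1$, be a path of real curves of degree $d$, nonsingular for $t<1$, such that $F_1$ has no real point of multiplicity $\ge d-3$. Then the diameter of the oval $O_t$ stays bounded away from zero. In particular, $O$ cannot be contracted to a solitary node.*

The proof uses a random choice, and I do not estimate the smallest degree.

**The method.** Finashin [F, §§3.2, 3.6] studies a nonsingular curve through a nearby reducible curve whose components move independently. His key observation concerns sweeping one component across the point where an oval of another is born. This reverses the sign of the equation there, and so exchanges the two kinds of solitary node. He uses the sweep to remove an obstruction.

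Here a similar sign reversal creates one. Suppose a small triangle of lines is smoothed to an oval. Sweeping a side across the opposite vertex would reverse the sign inside the oval, which a rigid isotopy cannot do. Thus each small triangle imposes an inequality, and so does each smoothed node. We build an arrangement for which these inequalities trap all the coefficients of the curve.

The trapping principle, rigidity together with a nowhere vanishing self-stress, is that of tensegrity theory [RW]. Encoding equations by incidences goes back to von Staudt and Mnëv [M]. The non-algebraic bending in §3.5 is the device used in [O, §1].

## 2. The line arrangement

An arrangement $L$ consists of lines $\ell_i=y+a_ix+b_i$ with distinct $a_i$, which we call slopes. Let $p_{ij}=\ell_i\cap\ell_j$, with abscissa $x_{ij}$. For a triple $T=\{i,j,k\}$ put $\pi_{T,i}=(a_i-a_j)(a_i-a_k)$ and

$$t_T=\sum_{i\in T}\frac{b_i}{\pi_{T,i}}=\sum_{i\in T}\frac{\ell_i(p)}{\pi_{T,i}}\quad\text{for every point }p. \tag{1}$$

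This is the signed size of the triangle $T$. The functions $\ell_i/(\pi_{T,i}t_T)$ are barycentric coordinates, and $\prod_i\pi_{T,i}<0$. Hence $\ell_T:=\ell_i\ell_j\ell_k$ has the sign of $-t_T$ inside the triangle.

Some triples will be *marked*, and two marked triples will share at most one line. A pair contained in no marked triple is *simple*. For each marked $T$ choose a vertex $p_T$, with abscissa $x_T$.

A *variation* $v$ assigns to each line an affine function $v_i(x)$, to be added to $\ell_i$. Put $\|v\|=\max_i\max(|v_i(1)|,|v_i(2)|)$, and use the dual norm for functionals. Define

$$D_Tv=\sum_{i\in T}v_i(x_T)/\pi_{T,i}.$$

By (1), $dt_T$ equals $D_T$ plus a term proportional to $t_T$.

Given *weights* $\lambda_T$ on the marked triples, call $\varphi_{T,i}=\lambda_T/\pi_{T,i}$ the *force* on line $i$ at $x_T$. Line $i$ is in *equilibrium* if $\sum_T\varphi_{T,i}=\sum_T\varphi_{T,i}x_T=0$. This says that $\sum\lambda_TD_T$ does not involve $v_i$. For a simple pair put

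$$\mu_{ij}=\frac{R_i(x_{ij})-R_j(x_{ij})}{a_j-a_i},\qquad\text{where}\quad R_i(x)=\sum_{T\ni i}\frac{\varphi_{T,i}}{x_T-x}.$$

Suppose a line carries exactly three forces in equilibrium, at distinct abscissae $x_0,x_1,x_2$. Then the first force $\varphi_0$ determines the others, they are nonzero if it is, and

$$R_i(x)=\frac{\varphi_0(x_0-x_1)(x_0-x_2)}{(x_0-x)(x_1-x)(x_2-x)}. \tag{2}$$

**Proposition 3.** *For every $B$ and all sufficiently large $d$ there is $K\ge d$ with the following property. For every $\tau\in(0,1/K]$ there exist a smooth family $L(u)$, $|u|\le1/K$, of arrangements of $d$ lines, a set of marked triples with a distinguished member $*$, weights $\lambda$ for $L^0=L(0)$, and a positive number $\varepsilon\le K^{-B}$, such that:*

**(A1)** *The coefficients of $L(u)$ and their first two derivatives are bounded by $K$. In $L^0$ we have $|a_i-a_j|\ge1/K$, and $|t_T|\ge1/K$ for every unmarked triple.*

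**(A2)** *For marked $T\ne*$ we have $|t_T(L(u))|\le\varepsilon$. Moreover $\lambda_*t_*(L(u))=e(u)\,u(\tau^2-u^2)$ with $1/K\le e(u)\le K$.*

**(A3)** *We have $1/K\le|\lambda_T|\le K$ for marked triples, $|\mu_{ij}|\ge1/K$ for simple pairs, and $\|\sum\lambda_TD_T\|\le K(\varepsilon+\tau^2)$.*

**(A4)** *There are four lines independent of $u$, called the frame, and a line $z$ with $|da_z/du|\ge1/K$. No three of these five lines form a marked triple. If $v$ vanishes on the frame and $v_z$ is constant, then $\|v\|\le K\max_{T\ne*}|D_Tv|$.*

**(A5)** *The family extends smoothly to a family $L(u,\theta)$ with the same frame and with $L(u,0)=L(u)$. For small $\theta>0$ it satisfies $\lambda_Tt_T>0$ for all marked $T\ne*$.*

**(A6)** *There is a triple $S$ whose three pairs are simple and whose triangle meets no other line of $L^0$. Whenever $S=\{i,j,k\}$, we have $\mu_{ij}\pi_{S,k}<0$.*

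We deduce the theorems in §3 and prove the proposition in §§4–5.

## 3. Trapping a rigid isotopy class

In this section $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le K^CY$, and $X\gtrsim Y$ means $|X|\ge K^{-C}Y$, where $C$ is an absolute constant. Apply Proposition 3 with

$$B=10C_0,\qquad \rho=K^{-C_0},\qquad \tau=\rho^3,\qquad\text{so that }\varepsilon\le\rho^{10}.$$

Here $C_0$ is large compared with the finitely many exponents $C$ that occur below. None of them depends on $C_0$.

### 3.1. Coordinates

Consider the curves

$$F=\prod_i\ell_i\cdot\Big(1+\sum_{\{i,j\}\text{ simple}}\frac{s_{ij}}{\ell_i\ell_j}+\sum_{T\text{ marked}}\frac{q_T}{\ell_T}\Big), \tag{3}$$

where $s_{ij}\in\mathbb R$ and the $q_T$ are real affine functions of $(x,y)$. Let $m$ be the largest absolute value of the $s_{ij}$ and of the coefficients of the $q_T$. We assume $\|L-L^0\|<\rho$ and $m<\rho$.

The parameters $(L,s,q)$ are smooth coordinates on an open set of curves of degree $d$. Indeed, the $\ell_i$ are the asymptotes of $F$. For fixed $L$, the map $(s,q)\mapsto F-\prod\ell_i$ is linear, with values in the polynomials of degree $\le d-2$. Both spaces have dimension $\binom d2$, so it suffices to check injectivity. If the sum of fractions in (3) vanishes, multiply it by $\ell_i$ and restrict to $\ell_i=0$. The surviving terms are proper rational functions of $x$ with disjoint sets of poles, so each vanishes. Hence $s=0$, and each $q_T$ vanishes on two lines, so $q=0$.

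Let $\mathcal B$ be the set of these curves whose frame lines are those of $L^0$. Let $G=PGL_3(\mathbb R)$.

Writing $q_T$ in terms of $1,\ell_i,\ell_j$, for $i,j\in T$, shows that

$$F/\textstyle\prod\ell_i-1\lesssim\rho\,r^{-3}\quad\text{at points of }\mathbb C^2\text{ where all }|\ell_i|\ge r,\quad 0<r\le1. \tag{4}$$

**Lemma 4.**

1. *A curve in $\mathcal B$ has multiplicity at most 3 at every real point.*
2. *The map $(g,F)\mapsto gF$ from $G\times\mathcal B$ to the space of curves is a local diffeomorphism.*
3. *Suppose that $F_n$ lies in a compact subset of $\mathcal B$, and that $g_nF_n$ converges to a curve with no real point of multiplicity $\ge d-3$. Then $g_n$ has a convergent subsequence.*

*Proof.* (1) The curve is nonsingular at infinity. Fix a real $x$. Any four lines contain an unmarked triple. So by (1) and (A1) there is $r\gtrsim1$ such that no four of the numbers $-a_ix-b_i$ lie within $8r$ of each other. Apply Rouché's theorem and (4) to the components of the union of the discs of radius $r$ about these numbers. Every root of $F(x,\cdot)$ has multiplicity at most 3.

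(2) In the coordinates $X=1/x$, $Y=y/x$, the $i$-th branch at infinity is $Y+a_i+b_iX+\kappa_iX^2+\dots=0$ with $\kappa_i\lesssim\rho$. The infinitesimal action of $G$ on its asymptote therefore differs by $O(\rho)$ from the action on the line $\ell_i$. The infinitesimal action on the four frame lines is an isomorphism onto $\mathbb R^8$, with inverse $O(1)$. So the orbits are transverse to $\mathcal B$, which has codimension 8.

(3) Pass to a subsequence and use the singular value decomposition of $g_n$. After absorbing the convergent orthogonal factors, we may assume that $F_n$ converges and that $g_n$ multiplies the coefficient of $X^\alpha Y^\beta Z^\gamma$ by $e^{\alpha w_n+\beta w_n'}$, where $w_n\ge w_n'\ge0$. By part 1, $\lim F_n$ contains a monomial with $\alpha\ge d-3$. By hypothesis, $\lim g_nF_n$ contains one with $\alpha+\beta\le d-4$. In $g_nF_n$, the ratio of the first coefficient to the second is bounded, and its absolute value is at least a positive constant times $e^{w_n}$. So $w_n$ is bounded. ∎

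### 3.2. The local inequalities

Fix $r_0\gtrsim1$ so small that, on the ball of radius $r_0$ about the point $p_{ij}$ or $p_T$ of $L^0$, every line outside the simple pair $\{i,j\}$ or marked triple $T$ satisfies $\ell_k\gtrsim1$. Let $\Delta_{ij}$ and $\Delta_T$ be the corresponding real discs. Dividing $F$ by those other lines gives, with $T=\{1,2,3\}$,

$$f_{ij}=\ell_i\ell_j(1+h)+h_i\ell_j+h_j\ell_i+s_{ij},$$

$$f_T=\ell_1\ell_2\ell_3(1+h)+h_1\ell_2\ell_3+h_2\ell_1\ell_3+h_3\ell_1\ell_2+q_T.$$

In each formula, $h_i/\ell_i$ is the sum of the remaining fractions in (3) that involve $\ell_i$, and $h$ is the sum of those involving no local line. The functions $h,h_i$ and their derivatives up to order three are $O(m)$ on the disc.

The function $f_{ij}$ is an $O(m)$ perturbation of a nondegenerate quadratic form. It has a unique critical point in $\Delta_{ij}$, at which $\ell_i,\ell_j=O(m)$. The critical value is $s_{ij}+O(m^2)$.

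Put $\sigma_T=\operatorname{sgn}\lambda_T$ and $\sigma_{ij}=-\operatorname{sgn}\mu_{ij}$. Call a nonsingular $F\in\mathcal B$ *admissible* if:

- for every simple pair, the critical value of $f_{ij}$ has sign $\sigma_{ij}$;
- for every marked $T$, the set $\{\sigma_Tf_T<0\}\cap\Delta_T$ has a component whose closure lies in the interior of $\Delta_T$.

The critical values of a nonsingular curve are nonzero. Every curve in $\mathcal B$ is transverse to $\partial\Delta_T$, because $f_T$ is $O(\rho)$-close in $C^1$ to a product of three lines through the centre. Hence admissibility is an open and closed condition on the nonsingular curves in $\mathcal B$.

Let $M$ be the maximum of $m$ and the $|t_T(L)|$ for marked $T$. Then $M\lesssim\rho$. For marked $T$, let $p$ be a vertex of the triangle $T$ in $L$, and put

$$\hat\ell_i=\ell_i+h_i(p),\qquad \hat t_T=\sum_{i\in T}\frac{\hat\ell_i}{\pi_{T,i}}=t_T(L)+\sum_{i\in T}\frac{h_i(p)}{\pi_{T,i}}.$$

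The next lemma is the quantitative form of the statement that a side cannot be swept across the opposite vertex.

**Lemma 5.** *If $F$ is admissible, then*

$$\sigma_{ij}s_{ij}\ge-O(M^2),\qquad \sigma_T\hat t_T\ge-O(M^2),\qquad q_T=O(M^2).$$

*Proof.* The first inequality follows from the formula for the critical value. For the others, drop the index $T$. Let $c$ be a minimum point of $\sigma f$ on the given component, and put $\nu=|c-p|+M$. The function $\Gamma=f-\hat\ell_1\hat\ell_2\hat\ell_3-q$ equals

$$h\ell_1\ell_2\ell_3+\sum(h_i-h_i(p))\ell_j\ell_k-\sum h_i(p)h_j(p)\ell_k-h_1(p)h_2(p)h_3(p),$$

with cyclic sums. Since $\ell_i(c)\lesssim\nu$, the function $\Gamma$ and its first two derivatives at $c$ are $O(M\nu)$.

The second derivative of $f$ at $c$ in the direction $(1,-a_i)$ is therefore $2\pi_i\hat\ell_i(c)+O(M\nu)$. As $c$ is a minimum of $\sigma f$,

$$\sigma\hat\ell_i(c)/\pi_i\ge-O(M\nu)\qquad(i=1,2,3).$$

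These three numbers have sum $\sigma\hat t=O(M)$. So each is $O(M)$, and hence $\nu\lesssim M$. Summing now gives $\sigma\hat t\ge-O(M^2)$. The equation $\nabla f(c)=0$ gives $\nabla q=O(M^2)$.

It remains to bound $q(c)$. Follow the ray $c-(0,\sigma\xi)$, $\xi\ge0$, until it leaves the component, at a zero of $f$. On the disc $f_{yyy}=6+O(M)$, and $f_{yy}(c)=O(M)$. At the exit point, Taylor's formula gives

$$0<-\sigma f(c)\le K^CM\xi^2-\tfrac12\xi^3\le O(M^3).$$

Thus $q(c)=f(c)-(\hat\ell_1\hat\ell_2\hat\ell_3)(c)-\Gamma(c)=O(M^2)$. ∎

### 3.3. Adding the inequalities

For $F\in\mathcal B$, define $u=u(F)$ by requiring that the line $z$ have the same slope in $L$ and in $L(u)$. By (A4) this is well defined and $u\lesssim\rho$.

**Lemma 6.** *If $F$ is admissible, then $\|L-L(u)\|\lesssim M+\varepsilon$ and*

$$K^{-C}M\le e(u)\,u(\tau^2-u^2)+K^C\varepsilon. \tag{5}$$

*Proof.* Put $\Psi(L)=\sum\lambda_Tt_T(L)$. By Lemma 5, $h_i(p)=\sum_js_{ij}/\ell_j(p)+O(M^2)$. On line $i$ we have $\ell_j=(a_j-a_i)(x-x_{ij})$. Replacing the coefficient of each $s_{ij}$ by its value at $L^0$, we obtain

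$$\sum\lambda_T\hat t_T-\sum\mu_{ij}s_{ij}=\Psi(L)+O(\rho M).$$

By Lemma 5 and the choice of signs, the left side equals $\sum|\lambda_T\hat t_T|+\sum|\mu_{ij}s_{ij}|+O(M^2)$. Also $M\lesssim\max|\hat t_T|+\max|s_{ij}|+M^2$. Using (A3) and absorbing the error terms gives

$$K^{-C}M\le\Psi(L). \tag{6}$$

Let $v=L-L(u)$. For $T\ne*$, (A2) gives $t_T(L)=D_Tv+O(\varepsilon+\rho\|v\|)$. So $\|v\|\lesssim M+\varepsilon$ by (A4). By (A3), $d\Psi=O(\rho)$ on the segment from $L(u)$ to $L$. Hence

$$\Psi(L)=\lambda_*t_*(L(u))+O(\varepsilon+\rho M).$$

Together with (6) and (A2), this proves (5). ∎

At $u=-\tau/2$ and at $u=2\tau$ the right side of (5) is negative, because $\tau^3=\rho^9$ and $\varepsilon\le\rho^{10}$. Therefore

$$\Omega=\{F\text{ admissible}:-\tau/2<u(F)<2\tau\}$$

is open and closed among the nonsingular curves in $\mathcal B$. On $\Omega$, Lemma 6 gives

$$M\lesssim\tau^3,\qquad\|L-L^0\|\lesssim\tau. \tag{7}$$

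So $\Omega$ has compact closure in $\mathcal B$. By Lemma 4, the map from $G\times\Omega$ to the space of nonsingular curves is a proper local diffeomorphism. We conclude:

**Corollary 7.** *The set $G\Omega$ is a union of rigid isotopy classes, and $G\times\Omega\to G\Omega$ is a covering.*

### 3.4. Proof of Theorem 2

For a pair $\{i,j\}$ in a marked triple $T=\{i,j,k\}$, put $\sigma_{ij}=\operatorname{sgn}\pi_{T,k}$. Now $\sigma_{ij}$ is defined for all pairs. Using the lines of $L(u,\theta)$, form

$$F_{u,\theta,\eta}=\prod_i\ell_i+\eta\sum_{i<j}\sigma_{ij}\prod_{k\ne i,j}\ell_k. \tag{8}$$

Suppose $u(\tau^2-u^2)>0$ and $|u|\le\rho^2$. For small $\theta>0$, (A2) and (A5) show that $t_T$ has sign $\sigma_T$ for every marked $T$. In particular the arrangement has only double points. For sufficiently small $\eta>0$, (8) is a nonsingular smoothing of it.

At the vertex $p_{ij}$ of a marked triangle $T=\{i,j,k\}$, the function $f_T$ takes the value $\eta\sigma_{ij}\pi_{T,k}t_T$, which has the sign of $t_T$. Inside the triangle $\ell_T$ has the opposite sign. So the triangle becomes an oval, with $\sigma_Tf_T<0$ inside. At a simple pair the critical value is $\eta\sigma_{ij}+O(\eta^2)$. Thus

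$$F'=F_{\tau/2,\theta,\eta}\in\Omega.$$

By (A6), the same sign computation shows that the triangle $S$ becomes an empty oval $O$ of $F'$. There is a fixed disc $\Delta$ about the centroid of $S$ on which all $\ell_i\gtrsim1$. By (4), no curve in $\mathcal B$ meets $\Delta$.

Take $F_0=F'$ and a path $F_t$ as in the theorem. By Corollary 7, for $t<1$ we can write $F_t=g_t\tilde F_t$, with $g_t\in G$ and $\tilde F_t\in\Omega$ continuous and $g_0=1$. The oval $g_t^{-1}O_t$ never meets $\Delta$, so it always encloses $\Delta$. By Lemma 4(3), $g_t$ stays in a compact subset of $G$. Hence the diameter of $O_t$ is bounded below. ∎

### 3.5. Proof of Theorem 1

**A second curve.** An ordered five-tuple of lines has a cross-ratio in $\mathbb{RP}^1$, namely that of the four points cut on the first line by the others. In $L^0$ no three of these four points are close together. So each cross-ratio is an $O(1)$-Lipschitz function of the arrangement near $L^0$. The cross-ratios of all arrangements satisfying (7) therefore lie in at most $d^5$ arcs, of total length $O(\rho^3)$.

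By (A4), the intersection point of $z$ with one of the frame lines moves with speed $\gtrsim1$. So, as $u$ runs over $[-\rho^2,-2\tau]$, one cross-ratio of $L(u)$ sweeps out an arc of length $\gtrsim\rho^2$. Hence this interval contains a value $u''$ such that $L(u'')$ is not projectively equivalent, under any relabelling, to an arrangement satisfying (7).

The union of the lines of $L(u'')$ is not in the closure of $G\Omega$. Otherwise, by Lemma 4(3), it would be projectively equivalent to a curve in $\overline\Omega$. That curve would be the union of its own asymptotes, which satisfy (7).

Thus $F''=F_{u'',\theta,\eta}\notin G\Omega$ for small $\theta$ and $\eta$. By Corollary 7, $F'$ and $F''$ are not rigidly isotopic.

**The equivariant isotopy.** Let $u$ run over $[u'',\tau/2]$. In $L(u,\theta)$ only the triangle $*$ can degenerate, and we prevent this by bending one of its lines $\ell_k$.

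Let $\chi$ be a smooth, real-valued, conjugation-invariant function on $\mathbb C^2$. Take it supported in the ball of radius $r_0$ about $p_*$, equal to 1 on the ball of half that radius, and with gradient $O(1)$. Choose a smooth real function $\beta(u)=O(\rho^2)$, zero at both ends of the interval, such that

$$\sigma_*\big(t_*(L(u,\theta))+\beta(u)/\pi_{*,k}\big)>0.$$

Replace $\ell_k$ by $\ell_k+\beta(u)\chi$.

The zero sets of the $d$ factors are now conjugation-invariant spheres, $C^1$-close to complex lines. Any two meet at one point, near which both are straight lines, and no three meet. Use these factors in (8). The result is a smooth family of sections of $\mathcal O(d)$ with conjugation-invariant zero sets.

For small $\eta>0$, uniformly in $u$, these sections are transverse to zero. Away from the double points this holds by stability of transversality. Near a double point the section is holomorphic, with one critical point, and the critical value is a nonzero multiple of $\eta$ to first order.

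We obtain a smooth family of invariant surfaces joining $F''$ to $F'$. Extend its velocity field to $\mathbb{CP}^2$ and average over conjugation to get an equivariant ambient isotopy. The surfaces are holomorphic near the double points and $C^1$-close to complex lines elsewhere, so they are symplectic. ∎

## 4. Circuits

We now prove Proposition 3. The difficulty is to make $\varepsilon$ smaller than any given power of all the other scales. We do this with incidence constructions that have many adjustable lines.

Fix a large integer $H$. From now on $c$, $C$ and $O(\cdot)$ have their usual meaning, and constants may depend on $H$.

A *circuit* is a configuration with three *top lines* $n_1,n_2,n_3$ of height $H$. Each line of positive height is called *internal*. It has four children, grouped in two pairs, and it joins the intersection points of the two pairs. Children have height one less than their parent, except that one child of each top line has height 0 and is called an *input*. The other lines of height 0 are *tuning lines*. There are $r=9\cdot4^{H-1}$ of them. Inputs and tuning lines together are the *leaves*, and they determine the circuit.

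We mark each triple formed by an internal line and one of its pairs of children. We also mark the *root* $\{n_1,n_2,n_3\}$. Let $\Phi$ be $t_{\rm root}$, viewed as a function of the leaves. The circuit is *closed* if $\Phi=0$.

A circuit is *regular* if the slopes in each marked triple are distinct and the three marked abscissae on each internal line are distinct. A regular circuit $\alpha$ has unique weights $\lambda^\alpha$ for which $\lambda^\alpha_{\rm root}=1$ and every internal line is in equilibrium. They are found from the top down, and all are nonzero. The functional

$$E_\alpha=\sum\lambda^\alpha_TD_T$$

consists of one nonzero force on each leaf. For a closed circuit $E_\alpha=d\Phi$. In particular $\partial\Phi/\partial b_i\ne0$ for every leaf $i$.

**Lemma 8.** *Consider circuits with disjoint sets of internal lines and with leaves taken from a common set. Assume that the leaves of each circuit are distinct, and that two circuits have at most one tuning line in common. Let some members of the common set, none of them a tuning line, be fixed distinct lines of $\mathbb{RP}^2$. Let the others be independent variables.*

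*Let $X,Y,Z$ be three different lines of this system, not all fixed and not forming a marked triple. Then $\det(X,Y,Z)$ does not vanish identically.*

*Proof.* Choosing points and lines from the top down shows that, for any given inputs, all joins and intersections are generically well defined and the marked points on each line are distinct. So moving a tuning line rotates each of its ancestors nontrivially, about the intersection point of that ancestor's other pair of children.

Use induction on the sum of $3^{\rm height}$ over $X,Y,Z$. If all heights are 0, the claim is clear. Otherwise let $X$ have the largest height.

Each of $Y,Z$ depends on at most a third of the tuning lines below $X$. Indeed, a leaf or a line of the same circuit involves at most one child of $X$. A line of another circuit involves at most one of these tuning lines, or two if it is a top line, in which case $X$ is a top line too.

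So there is a tuning line that moves $X$ and fixes $Y$ and $Z$. The same argument for pairs shows that $Y\ne Z$ generically. As this tuning line moves, $X$ rotates about $P\cap P'$, where $\{P,P'\}$ is a pair of its children. If the determinant vanishes identically, then $Y\cap Z=P\cap P'$.

Since $\{X,Y,Z\}$ is unmarked, we may assume $Z\notin\{P,P'\}$. The triple $\{P,P',Z\}$ is then identically concurrent and not all fixed. It is unmarked, since $Z\ne X$. This contradicts the induction hypothesis. ∎

We will also use the following count.

(†) Three lines of a circuit, other than the root triple, depend on at most seven of the nine subtrees of height $H-1$.

**Lemma 9.** *Let $U=[1,2]\times[0,1]$ in the $(a,b)$-plane. Let $\ell_1,\ell_2,\ell_3$ have distinct slopes and meet at a point with abscissa $\xi$, and put $Dv=\sum v_k(\xi)/\pi_k$. For every $\eta>0$ there is a closed regular circuit $\alpha$ with these inputs such that:*

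1. *the tuning lines lie in the interior of $U$;*
2. *$\|E_\alpha-D\|<\eta$, and the forces on the inputs act at abscissae within $\eta$ of $\xi$;*
3. *for each simple pair of internal lines, $\mu_{ij}(\lambda^\alpha)$ is defined and nonzero.*

*Proof.* Closed circuits with given inputs have the following independent parameters: the root point, the slopes of the non-input lines, and the abscissae of the non-root marked points that do not lie on inputs.

Let $\kappa$ be small. Put the root point at distance $\kappa^2$ above the common point of the inputs. Let $n_k$ meet $\ell_k$ at abscissa $\xi+\kappa$, so that their slopes differ by $\kappa$. Put the third marked point of $n_k$ at abscissa $\xi+1$.

Choose the other parameters independently of $\kappa$, so that no further degeneration of regularity occurs as $\kappa\to0$ and the tuning lines converge to interior points of $U$. The latter is possible because every affine line has an interval of points lying on lines from the interior of $U$.

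The forces on $n_k$ at $\xi$, $\xi+\kappa$, $\xi+1$ are

$$1/\pi_k+O(\kappa),\qquad-1/\pi_k+O(\kappa),\qquad O(\kappa).$$

In any marked triple, $\sum\varphi_i=\sum a_i\varphi_i=0$. So the force on $\ell_k$ is $1/\pi_k+O(\kappa)$, and the force on the line paired with $\ell_k$ is $O(\kappa)$. All lower forces are then $O(\kappa)$. This gives properties 1 and 2 for small $\kappa$.

Now perturb the parameters. For any unmarked triple, (†) gives a tuning line on which the triple does not depend, and we can solve $\Phi=0$ for the coefficient $b$ of that line. By Lemma 8, a generic closed circuit therefore has no unmarked concurrence. Its slopes are distinct, so the $\mu_{ij}$ are defined.

Let $\{i,j\}$ be a simple pair of internal lines, with the height of $i$ at most that of $j$. Then $i$ is not a top line and $j$ is not below $i$. Move one of the two lower marked points of $i$. This changes neither $R_j(x_{ij})$ nor the upper force on $i$. By (2), it changes $R_i(x_{ij})$. Hence $\mu_{ij}\not\equiv0$, and property 3 holds generically. ∎

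Given such a circuit, choose a small box $V\subset U^r$ about its tuning lines, and then a much smaller neighbourhood $W$ of its inputs. We call these data a *pattern of accuracy $\eta$*. On $V\times W$, regularity and properties 2 and 3 persist with uniform bounds, and $|\partial\Phi/\partial b_i|\ge c$ for each leaf. For inputs in $W$, either sign $\sigma$, and small $\varepsilon$, it follows that:

(‡) The set $\{0<\sigma\Phi<\varepsilon\}\subset V$ has measure at least $c\varepsilon$. If all tuning lines but one are fixed, its slice has measure at most $C\varepsilon$.

## 5. Proof of Proposition 3

Let $N$ be large in terms of $H$. Put $\varepsilon=N^{-r}$, and let $0<\tau\le1/N$. In this section $\lesssim$ and $\gtrsim$ hide a power of $N$ whose exponent is **absolute**. Constants depending on $H$ are absorbed into one factor $N$. All estimates are uniform in $\tau$.

### 5.1. Moving lines and special lines

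In homogeneous coordinates $X_1,X_2,X_3$, with $(u_1,u_2,u_3)=(1,-1,2)$, define four *moving lines*:

$$z(u)=(1-3\tau^2+2u)X_1+(3-\tau^2+2u)X_2+(2+4\tau^2-9u)X_3,$$

$$w_k(u)=z(u)-(u-u_k)X_k\qquad(k=1,2,3).$$

Direct expansion gives

$$\det(w_1,w_2,w_3)=6u(\tau^2-u^2). \tag{9}$$

Each moving line rotates about a centre independent of $u$. At $\tau=u=0$ the data are:

| line | coefficients | centre |
|---|---|---|
| $z$ | $(1,3,2)$ | $c_0=(-31,13,-4)$ |
| $w_1$ | $(2,3,2)$ | $c_1=(-31,20,1)$ |
| $w_2$ | $(1,2,2)$ | $c_2=(-20,13,-3)$ |
| $w_3$ | $(1,3,4)$ | $c_3=(-19,9,-2)$ |

Among the seven lines $z,w_k,X_k$, the only concurrent triples are $\{z,w_k,X_k\}$ and $*=\{w_1,w_2,w_3\}$. Each centre lies on just one of the seven lines. Mark these four triples. Draw two generic lines through each centre, and mark the triple they form with the moving line. Choose a generic affine chart. Note that no two moving lines form a simple pair.

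Give $*$ the weight $\pm1$, with the sign required by (A2). Equilibrium of the $w_k$ then determines nonzero weights on six more triples, and hence three forces on $z$. These forces represent the derivative of $\lambda_*t_*$ with respect to $z$, when each $w_k$ is kept through $c_k$ and $z\cap X_k$. By (9), their moment about $c_0$ is $O(\tau^2)$.

Their sum is nonzero at $\tau=0$. To see this, write $z=\sum z_kX_k$. Up to a nonvanishing factor, $t_*$ equals

$$1-\sum_k z_k\,X_k(c_k)/z(c_k).$$

The derivative of this function in $z_1$ at $(1,3,2)$ is $2-\frac{60}{13}+\frac{19}4\ne0$. So the three forces are not in equilibrium, although their moment about $c_0$ vanishes.

Choose the weight at $c_0$ to cancel their sum. We obtain weights $\lambda^{\rm mov}$ on eight triples, bounded and bounded away from zero. The $w_k$ are in equilibrium, and $z$ is in equilibrium up to $O(\tau^2)$.

The *special lines* are:

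- the three lines $X_k$ and the eight lines through the centres;
- three lines forming a triple $S$, obtained from three generic lines through a generic point of abscissa 0 by translating one of them by $\delta=N^{-81}$;
- $J$ generic *spare* lines, where $J$ is the number of internal lines in a circuit.

These lines and the moving lines at $u=0$ have pairwise distinct limits as $\tau,\delta\to0$.

### 5.2. Anchors and tasks

**Reference lines.** Take four generic lines, and consider all lines obtained from them by repeatedly joining two intersection points. This is the classical Möbius net. It consists of the lines that are rational in the projective frame given by the four, so it is dense. By genericity none of its lines is vertical and no two are parallel.

Let $U^*$ be the union of $U$ and the limits of the special lines. For $\ell\in U^*$ and $\xi\in\{1,\dots,5\}$, let $\ell^\pm$ be the lines of slopes $a_\ell\pm1$ meeting $\ell$ at abscissa $\xi$. For this triple,

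$$Dv=-v_\ell(\xi)+\tfrac12\big(v_{\ell^+}(\xi)+v_{\ell^-}(\xi)\big). \tag{10}$$

Choose a pattern of accuracy $1/4$ for it. By density and compactness, finitely many of these patterns and finitely many net lines suffice in the following sense. For each $\xi$, every line near $U^*$ forms an allowed input triple with two of these net lines, and also with all sufficiently small perturbations of them.

Enlarge these net lines to a finite set $\mathcal R$ containing the four initial lines, their three diagonals, and all intermediate lines in the constructions. Every line of $\mathcal R$ then has two distinct points at which it meets two other lines of $\mathcal R$. For each concurrent triple in $\mathcal R$ choose a pattern of accuracy $\eta_0$. The number $\eta_0$ depends only on $\mathcal R$ and is fixed in Lemma 11.

Replace each line of $\mathcal R$ by three *reference lines*, chosen independently and uniformly in a small square about it. The squares are independent of $N$, and so small that all the input triples above remain allowed.

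**Base lines.** Choose a prime $Q\in[N^3,2N^3]$. For each element of $\{1,\dots,r\}\times\mathbb F_Q$ take a *group* of $N^2$ *base lines*, split into $N$ blocks of $N$ lines. All base lines are chosen independently and uniformly in $U$.

Special, reference and base lines are called *anchors*. There are $O(N^5)$ of them.

**Tasks.** A *task* is a triple of anchors together with a pattern for which it is an allowed input. We use the following tasks:

- for each concurrent triple in $\mathcal R$, the 27 corresponding triples of reference lines;
- for each base or special line $\ell$ and each $\xi\in\{1,\dots,5\}$, the nine triples formed by $\ell$ and reference lines for its two net lines.

Give each task six *slots*, three for each sign. Assign to each slot its own affine function $\psi:\mathbb F_Q\to\mathbb F_Q$, so that the three slots of one task and sign receive functions with the same slope. This is possible because there are $O(N^5)$ slots and $Q^2\ge N^6$.

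A slot will take its $k$-th tuning line from the group $(k,\psi(k))$. Thus two slots share at most one group, and the three slots of one task and sign share none.

**The degree.** Each slot will receive one circuit. Let $C_1N^5$ bound the resulting number of lines, with $C_1$ an integer. Add $2C_1N^5$ *spare slots* to one reference task, each with its own $\psi$. A spare slot contributes $J$ lines. A spare special line, with its circuits, contributes a number of lines congruent to 1 modulo $J$. By discarding spare lines and slots we can obtain any total $d\in[C_1N^5,2C_1N^5]$. These intervals cover all large integers.

### 5.3. Choosing the circuits

A *candidate* for a slot consists of an index $n\le N$ and one line from the $n$-th block of each of its $r$ groups. We exclude an index $n$ if one of these blocks contains an input of the slot. At most one index is excluded. A candidate *succeeds* if it lies in $V$ and $0<\sigma\Phi<\varepsilon$, where $\sigma$ is the sign of the slot.

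**Lemma 10.** *With probability tending to 1 as $N\to\infty$, every slot has a successful candidate, and every choice of successful candidates gives an arrangement in which*

$$|a_i-a_j|\ge cN^{-80},\qquad|t_T|\ge cN^{-80}\quad\text{for all unmarked }T\ne S.$$

*Proof.* Fix a slot and condition on its inputs. For an allowed index $n$, let $Y$ be the number of successes among the $N^r$ candidates. By (‡), $\mathbb EY\ge c$ and $\mathbb EY^2\le(1+C)\mathbb EY$. So $\Pr(Y>0)\ge c/(1+C)$. Different indices give independent trials. Thus the slot fails with probability exponentially small in $N$, which proves the first claim.

We need an elementary estimate. If $P$ has degree at most 3 in each variable, then on a fixed box

$$\int|P|^{-1/4}\le C\|P\|^{-1/4}, \tag{11}$$

where $\|P\|$ is the largest absolute value of a coefficient. In one variable this follows by factoring $P$ and applying Hölder's inequality. The general case follows by integrating one variable at a time. The exponent does not depend on the number of variables.

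Consider an unmarked triple chosen from the anchors, the moving lines at $u=0$, the line at infinity, and the internal lines of $j\le3$ candidates for distinct slots. There are $O(N^{18+rj})$ choices, including the choices of patterns and reference inputs. Triples of nonrandom lines were dealt with in §5.1, so we omit them.

Compute homogeneous coordinates of internal lines by cross products. These coordinates are multilinear in the leaves. So the determinant $P$ of the triple has degree at most 3 in each variable. Up to renaming variables, only boundedly many such polynomials occur. They depend continuously on $(\tau,\delta)$, and they are nonzero at $\tau=\delta=0$ by Lemma 8. By (11),

$$\Pr(|P|<N^{-80})\le CN^{-20}.$$

By (†), and because two candidates share at most three base lines, each of the $j$ candidates has a tuning line that occurs neither in $P$ nor in the other candidates. Condition on all lines except these $j$. By (‡), all $j$ candidates succeed with conditional probability at most $C\varepsilon^j$.

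Hence the expected number of triples with successful candidates and $|P|<N^{-80}$ is

$$\sum_{j\le3}O\big(N^{18+rj}\,\varepsilon^j\,N^{-20}\big)=O(N^{-2}).$$

For successful candidates, the coefficients $a_i,b_i$ and the homogeneous coordinates are bounded. So $|P|\ge N^{-80}$ gives the bound on $t_T$. Triples containing the line at infinity give the bound on slopes. ∎

Fix such an arrangement. It has one circuit $\alpha$, of sign $\sigma_\alpha$, for each slot. Any two marked triples share at most one line.

Conditions (A1) and (A2) now hold with $K$ an absolute power of $N$. The triangle $S$ has diameter $O(N^{-81})$, while every other line is at distance at least $cN^{-80}$ from its vertices. So no other line meets it. For large $H$, the abscissae of distinct marked triples and simple pairs on any one line differ by $\gtrsim1$.

### 5.4. Rigidity and balancing

Let $Z$ consist of at most two arbitrary lines together with any set of special lines. A circuit *avoids* $Z$ if none of its lines is in $Z$. A *frame outside $Z$* consists of one reference line not in $Z$ for each of the four initial lines of $\mathcal R$.

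**Lemma 11.** *Let $v$ be a variation of the anchors outside $Z$ that vanishes on a frame outside $Z$. Suppose $\sigma_\alpha E_\alpha(v)\ge-1$ for every circuit avoiding $Z$. Then $\|v\|\le C$.*

*Proof.* Consider a task whose inputs lie outside $Z$. For each sign, its three circuits share only their inputs, so one of them avoids $Z$. Using both signs gives

$$|Dv|\le1+\eta\|v\|,$$

where $D$ and $\eta$ are the functional and the accuracy of the pattern.

Choose a reference line outside $Z$ for each member of $\mathcal R$, extending the frame. Following the construction of $\mathcal R$, the reference tasks bound the variation of each chosen line at two distinct abscissae in terms of earlier lines. They then bound the variations of the remaining reference lines. So on the reference lines $v$ has norm at most $C_{\mathcal R}(1+\eta_0\|v\|)$, where $C_{\mathcal R}$ depends only on $\mathcal R$. Set $\eta_0=1/(4C_{\mathcal R})$.

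For every other anchor use (10) with $\xi=1,2$. We get $\|v\|\le C_{\mathcal R}+1+\frac12\|v\|$. ∎

This proves (A4), with any frame of reference lines. Indeed, suppose $|D_Tv|\le1$ for all marked $T\ne*$. Then $|E_\alpha v|\le C$, so Lemma 11 bounds $v$ on the anchors. Each internal line is then controlled by its two pairs of children. The line $z$ is controlled by its centre and its slope, and $w_k$ by its centre and the triple $\{z,w_k,X_k\}$.

By convex duality, Lemma 11 also says that every functional of norm at most $1/C$ on these variations is a convex combination of $0$ and the functionals $-\sigma_\alpha E_\alpha$. So, given any weights $\omega$, we can add a nonnegative combination of the $\sigma_\alpha\lambda^\alpha$, using only circuits that avoid $Z$, to bring every anchor outside $Z$ and the frame into equilibrium. The coefficients are $\lesssim\max|\omega_T|$. We call this *balancing outside $Z$*.

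The frame needs no separate treatment. Projective transformations preserve concurrence, so $D_Tv\lesssim\varepsilon$ when $v$ comes from an infinitesimal projective transformation of bounded norm. Such variations take arbitrary values on the frame. Hence, for any weights $\omega$,

$$\Big\|\sum\omega_TD_T\Big\|\lesssim\Big\|\text{the part of }\sum\omega_TD_T\text{ off the frame}\Big\|+\varepsilon\max|\omega_T|. \tag{12}$$

### 5.5. The weights

**Step 1: nonzero weights.** Start with $\lambda^{\rm mov}+\sum_\alpha\sigma_\alpha\lambda^\alpha$ and balance it with $Z=\varnothing$. Every $\sigma_\alpha\lambda^\alpha$ now has coefficient at least 1, and all weights are $\lesssim1$. By (12), $\|\sum\lambda_TD_T\|\lesssim\varepsilon+\tau^2$.

**Step 2: the triangle $S$.** Let $j\in S$, and let $x',x''$ be the abscissae of the two vertices of $S$ on line $j$. They are close to 0, and $x'-x''\gtrsim1$. Choose five circuits with input $j$, one for each $\xi=1,\dots,5$, with alternating signs. By (10), the weights $\sigma_\alpha\lambda^\alpha$ exert forces of alternating signs on $j$, at abscissae within $1/4$ of $1,\dots,5$.

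The four functions

$$1,\qquad x,\qquad\frac1{x-x'},\qquad\frac1{x-x''}$$

form a basis of the space of cubics divided by $(x-x')(x-x'')$, and this denominator is positive at the five abscissae. So the five vectors of values span $\mathbb R^4$. Their unique linear relation, given by the fourth divided difference, has alternating signs.

A nonnegative combination of the five circuits, with coefficients $\lesssim1$, can therefore preserve the equilibrium of $j$ and give $R_j(x')$ and $R_j(x'')$ any prescribed bounded values. For $S=\{i,j,k\}$ prescribe $R_j(x_{ij})=a_j\operatorname{sgn}\pi_{S,k}$. Do this for all three lines of $S$, and balance the added weights outside the set of special lines. Now $\mu_{ij}=-\operatorname{sgn}\pi_{S,k}$, and the conclusions of Step 1 still hold.

**Step 3: all simple pairs.** For each simple pair we construct a linear combination $\omega^{ij}$ of the $\lambda^\alpha$ with

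$$\omega^{ij}_T\lesssim1,\qquad\Big\|\sum\omega^{ij}_TD_T\Big\|\lesssim\varepsilon,\qquad\mu_{ij}(\omega^{ij})\gtrsim1.$$

Suppose first that one of the lines, say $j$, is an anchor. There are three circuits that have $j$ as an input and do not contain $i$, because reference lines and slots both come in threes. Combine them so that their forces on $j$ are in equilibrium, with one force equal to 1. Balance outside $\{i,j\}$. Then $R_i=0$, and $R_j(x_{ij})\gtrsim1$ by (2).

Otherwise one of the lines, say $j$, is internal to a circuit $\alpha$, since two moving lines never form a simple pair. Balance $\lambda^\alpha$ outside $\{i,j\}$. If $i$ is not in $\alpha$, then again $R_i=0$ and (2) applies. If $i$ is in $\alpha$, it is internal, and Lemma 9(3) applies. In each case (12) gives the second estimate.

Finally, add $\sum\gamma_{ij}\omega^{ij}$ to the weights, with the $\gamma_{ij}$ independent and uniform in $[0,\gamma]$. Choose $\gamma\gtrsim1$ small enough that all circuit coefficients stay at least $1/2$ and the three signs from Step 2 persist. Each $\mu_{ij}$ is an affine function of $\gamma_{ij}$ with slope $\gtrsim1$, and there are $O(N^{10})$ simple pairs. A union bound therefore gives a choice for which all $\mu_{ij}\gtrsim1$. This proves (A3) and (A6).

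### 5.6. Conclusion

To obtain (A5), keep the anchors fixed. Working upwards in each circuit, move each internal line so that its two lower triples satisfy $t_T=\theta\operatorname{sgn}\lambda_T$. This is possible by the implicit function theorem, since the two abscissae are distinct. In the same way, adjust $z$ at its centre while keeping its slope, and then adjust each $w_k$.

The only other marked triples besides $*$ are the roots. For each root, both $t_T$ and $\lambda_T$ have sign $\sigma_\alpha$ at $\theta=0$, and this persists for small $\theta$.

Thus (A1)–(A6) hold with $K=N^A\ge d$ for an absolute constant $A$, provided $H$ is large and $N$ is large in terms of $H$. Given $B$, choose $H$ so that $r\ge AB$. Then $\varepsilon=N^{-r}\le K^{-B}$. This proves Proposition 3, and with it Theorems 1 and 2. ∎
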